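\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rems}[thm]{Remarks}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\rmT}{\mathrm{T}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\ue}{\mathrm{e}}
\newcommand{\ui}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spn}{span}

\begin{document}

\title[Sharp transference on Hilbert spaces]{The Sharp Transference
Principle for Semigroups on Hilbert Spaces and the Logarithm in Peller's
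Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a $C_0$-semigroup with bound $M$ on a Hilbert space and a measure $\mu$
on $[a,b]$, Haase's transference principle bounds the norm of
$\int T(s)\,\mu(\ud s)$ by $cM^2(1+\log(b/a))$ times
$\|\widehat\mu\|_\infty$. We show that the optimal factor has the order
\[
 M^2\,\bigl(1+\log(b/a)\bigr)\,\bigl(1-M^{-2}\bigr)^{\frac12\log^*(b/a)},
\]
where $\log^*$ is the iterated logarithm. The estimate is two-sided, with
absolute constants for $M\ge2$ and $b\ge2a$. We also determine the exact
order in Peller's logarithmic estimate for polynomials of a power-bounded
operator. In particular, every power-bounded Hilbert space operator
satisfies $\|f(T)\|\le o(\log n)\|f\|_\infty$ for polynomials of degree $n$,
even with matrix coefficients. An application to similarity to contractions
is given.
\end{abstract}

\maketitle

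\section{Introduction and Summary}

This article has two aims. In Sections \ref{s.forms} and \ref{s.upper} we
show that on Hilbert spaces the logarithmic factor in Haase's transference
principle \cite{Haa11} can be replaced by a smaller one. In Sections
\ref{s.sys} and \ref{s.lower} we show that the new factor is optimal.
Section \ref{s.pel} contains the consequences for a theorem of Peller
\cite{Pel82}.

\medskip

Let $(T(s))_{s\ge0}$ be a $C_0$-semigroup on a Hilbert space with
$\|T(s)\|\le M$ for $s\le b$, and let $\mu$ be a complex measure on $[a,b]$,
where $0<a<b$. We are interested in the operator
\[ \rmT_\mu:=\int T(s)\,\mu(\ud s). \]
In this situation, and for $p=2$, the transference principle
\cite[Theorem 4.1]{Haa11} reads
\begin{equation}\label{e.haase}
 \|\rmT_\mu\|\le c\,M^2\,(1+\log(b/a))\,\|\widehat\mu\|_\infty .
\end{equation}
Its discrete ancestor is Peller's estimate: if $\|T^k\|\le M$ for all $k$ and
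$f$ is a polynomial of degree $n$, then
\begin{equation}\label{e.peller}
 \|f(T)\|\le c\,M^2\,\log(n+2)\,\|f\|_\infty .
\end{equation}
Haase obtains \eqref{e.haase} by factorizing $\rmT_\mu$ over a convolution
operator with the help of two scalar weights. By a lemma of Haase and
Hyt\"onen \cite[Lemma A.1]{Haa11}, no choice of these weights does better.

The method was developed further by Haase and Rozendaal \cite{HR13}. The
associated Besov calculus was constructed in full by Batty, Gomilko and
Tomilov \cite{BGT21}, and Arnold and Le Merdy \cite{ALM20}, following an idea
of Peller, extended it to a strictly larger algebra. These calculi do not
lower the order of growth in \eqref{e.haase}; see Remarks \ref{r.final}.
Pisier \cite{Pis01} showed that the Schur multiplier condition behind Peller's
estimates does not characterize the coefficients of power-bounded operators.

As to lower bounds, Lebow \cite{Leb68} proved, using Foguel's operator
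\cite{Fog64}, that some unbounded factor is needed in \eqref{e.peller}. Vitse
\cite{Vit04} showed that $\log n$ is the exact order for Tadmor--Ritt
operators on Banach spaces. On Hilbert spaces, the closest result known to us
is due to Schwenninger \cite{Sch16}. For each $\gamma<1$ he finds an analytic
semigroup, with generator $-A$, for which the norm of
$f\mapsto f(A)T(\eps)$ on $\mathrm H^\infty$ grows like $|\log\eps|^\gamma$.
The survey \cite{BB13} describes the logarithm in \eqref{e.peller} as best
possible. We shall see that this is true if $M$ may grow with $n$, and false
for each fixed $M$.

\medskip

Let $\log^*r$ be the number of times one has to apply $\log$ to $r$ in order
to reach a number $\le1$, and put
\[
 \theta=\theta(M):=1-M^{-2},\qquad
 \Omega_M(r):=(1+\log r)\,\theta^{\frac12\log^*r}\qquad(r\ge1).
\]
Our main result (Theorems \ref{t.cont} and \ref{t.opt}) is that
\begin{equation}\label{e.main}
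 \|\rmT_\mu\|\le C\,M^2\,\Omega_M(b/a)\,\|\widehat\mu\|_\infty ,
\end{equation}
and that this bound is \emph{attained}, up to a constant, for every $M>1$ and
all $b\ge2a$. The constants are uniform as long as $M$ stays away from $1$.
The discrete version of \eqref{e.main} holds for matrix polynomials (Theorem
\ref{t.disc}), and the optimal factor in \eqref{e.peller} has the order
$M^2\Omega_M(n/M^2)$ for all $n\ge M^2$ (Theorem \ref{t.pel}). For fixed
$M>1$ this is $o(\log n)$, but it eventually exceeds
$\log n/\log\cdots\log n$ with any fixed number of logarithms in the
denominator. All our results concern Hilbert spaces; we do not improve
Haase's theorem on other Banach spaces.

\medskip

Let us indicate where $\Omega_M$ comes from. The logarithm counts dyadic
scales, and we study the average contribution $\kappa(N)$ of one scale among
$N$. A bounded function can oscillate only on a sparse family of places and
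scales. On the part of an orbit that meets this family again and again there
is cancellation. Of the remaining part, only a portion that dies out
contributes, and it carries at most the fraction $1-M^{-2}$ of the energy,
because the rest has to restore the norm of the orbit later. So $\kappa$ drops
by the factor $\theta$ when $N$ is exponentiated twice. Conversely, we build a
recursive version of Foguel's operator in which each step exponentiates the
number of scales twice and costs the same factor $\theta$.

\bigskip\noindent
\emph{Terminology.}\\
Throughout, $M_*\in(1,2]$ is fixed and $M\ge M_*$. The positive constants
$c,C$, and those implicit in $\lesssim$, $\gtrsim$, $\asymp$, depend at most
on $M_*$. Note that $\Omega_M(r)\gtrsim1$, and that
$\Omega_M(r)\asymp\Omega_M(r')$ if $1+\log r\asymp1+\log r'$. Hilbert spaces
are complex, and $1$ also denotes identity operators. We write
$\widehat\mu(t)=\int\ue^{-\ui st}\mu(\ud s)$. For a polynomial
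$f=\sum c_nz^n$ with matrix coefficients, $f(T):=\sum c_n\otimes T^n$, and
$\|f\|_\infty$ is the supremum of $\|f(z)\|$ over the unit circle $\T$. The
\emph{frequencies} of a function on $\T^q$ are the indices of its non-zero
Fourier coefficients. Integrals over $\T^q$ refer to normalized Haar measure.

\section{Transference Identities for Triangular Matrices}\label{s.forms}

Let $T$ act on a Hilbert space $H$, with $\|T^n\|\le M$ for all $n$, and let
$K$ be a finite-dimensional Hilbert space. We let $T$ and the operators on
$K$ act on $K\otimes H$, where they commute. For a matrix
$A=(a_{ts})_{0\le s,t<2^N}$ of operators on $K$ and families $x=(x_s)$,
$y=(y_t)$ in $K\otimes H$ define
\[
 \Phi(A;x,y):=\sum_{s<t}\langle a_{ts}T^{t-s-1}x_s,y_t\rangle ,
\]
\[
 [x]^2:=\sum_s\sup_{n\ge0}\|T^nx_s\|^2,\qquad
 [y]_*^2:=\sum_t\sup_{n\ge0}\|T^{*n}y_t\|^2 .
\]
Then $\|x\|\le[x]\le M\|x\|$. For $N\ge1$ let $\kappa(N)$ be the least
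constant such that
\[ |\Phi(A;x,y)|\le\kappa(N)\,N\,\|A\|\,[x]\,[y]_* \]
for all \emph{lower triangular} $A$ and all $H,T,K,x,y$ as above.

Let $\cD_k$ be the $*$-algebra of matrices that are block diagonal with
respect to the dyadic intervals of length $2^k$, and let $E_k$ be the block
diagonal projection onto $\cD_k$. It is a positive contraction and a
$\cD_k$-bimodule map. The map $\Delta_k:=E_{k+1}-E_k$ takes the off-diagonal
parts of $2\times2$ block matrices, so it is a contraction too. The analogue
of the Besov norm is
\[ \|A\|_\cB:=\sum_{0\le k<N}\|\Delta_kA\| . \]
If $E_kA=0$, then
\begin{equation}\label{e.besov}
 \|\omega A\|_\cB\le\|\omega\|\,\|A\|_\cB\quad(\omega\in\cD_k),
 \qquad \|A\|_\cB\le L\|A\|\quad\text{if }A\in\cD_{k+L}.
\end{equation}
As in Haase's factorization, we pass from vectors to pieces of orbits. For a
dyadic interval $Q$ of length $2^k$ let
\[
 x^k_Q:=(T^{\max Q-s}x_s)_{s\in Q},\qquad
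 y^k_Q:=(T^{*(t-\min Q)}y_t)_{t\in Q}.
\]
These are vectors in $K^Q\otimes H$. We regard $x^k$ and $y^k$ as families
indexed by $Q$, so that $[x^k]^2=\sum_Q\sup_n\|T^nx^k_Q\|^2$. The algebra
$\cD_k$ acts on such families.

\begin{lemma}\label{l.basic}
\begin{enumerate}[a)]
\item $[x^k]$ and $[y^k]_*$ are non-increasing in $k$.
\item $|\Phi(A;x,y)|\le\|A\|_\cB[x][y]_*$ for every $A$.
\item If $A$ is lower triangular, $k+L\le N$ and $\omega,\omega'\in\cD_k$,
then
\[
 |\Phi(\omega'^*(E_{k+L}A-E_kA)\omega;x,y)|
 \le\kappa(L)\,L\,\|A\|\,[\omega x^k]\,[\omega'y^k]_* .
\]
\item $\kappa(N)\le1$, and $\kappa(N)\le2\kappa(L)$ for $N\ge L$.
\item For strictly lower triangular $h$ put
$(\pi(h)x)_t:=\sum_{s<t}h_{ts}T^{t-s}x_s$. Then
$\|\pi(h)x\|\le M\|h\|_\cB[x]$, and $\Phi(Ah;x,y)=\Phi(A;\pi(h)x,y)$ for
strictly lower triangular $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $Q',Q''$ are the two halves of $Q$, then
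$x^{k+1}_Q=(T^{2^k}x^k_{Q'},x^k_{Q''})$, and similarly for $y$. This gives a).

Let $Q,Q'$ be the $p$-th and the $p'$-th interval of length $2^k$, with
$p<p'$. For $s\in Q$ and $t\in Q'$,
\[ t-s-1=(t-\min Q')+2^k(p'-p-1)+(\max Q-s). \]
Hence the form in c) is a sum over the dyadic intervals $P$ of length
$2^{k+L}$. The summand is the form $\Phi$ belonging to $T^{2^k}$, evaluated at
the diagonal block $A_P$, read as a $2^L\times2^L$ matrix over $K^{2^k}$, and
at the parts of $\omega x^k$ and $\omega'y^k$ in $P$. The Cauchy--Schwarz
inequality yields c). For $L=1$ each summand is a single inner product, so
$|\Phi(\Delta_kA;x,y)|\le\|\Delta_kA\|\,\|x^k\|\,\|y^k\|$ for arbitrary $A$.
This proves b), and hence $\kappa\le1$.

By a) and c) the function $N\kappa(N)$ is subadditive. Padding with zeros
shows that it is non-decreasing. So
$N\kappa(N)\le\lceil N/L\rceil L\kappa(L)$, which gives d). The estimate in e)
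follows from b) and $\langle\pi(h)x,y\rangle=\Phi(h;Tx,y)$. The identity
follows by multiplying out.
\end{proof}

\section{A Sharper Transference Principle}\label{s.upper}

\subsection{The gain at a double exponential}

\begin{prop}\label{p.gain}
For $L\ge1$ let $L':=L\cdot2^{8L}\cdot2^{3\cdot2^{16L}}$. Then
\[ \kappa(L')\le\theta\,\kappa(L)+CM^22^{-L}. \]
\end{prop}

\begin{proof}
Put $B:=2^L$, $R:=B^8$, $r:=B^{16}$, $D:=2^{3r}$ and $N:=LRD=L'$. Let $A$ be
lower triangular of size $2^N$, and let $\|A\|,[x],[y]_*\le1$. We abbreviate
$\Phi(\cdot):=\Phi(\cdot\,;x,y)$. The indices $0\le i<RD$ are grouped into $D$
\emph{windows}: for $0\le J<D$, the notation $i\in J$ means
$JR\le i<(J+1)R$. With $k_J:=JRL$ let
\[
 A_i:=E_{(i+1)L}A-E_{iL}A,\qquad
 G_J:=\sum_{i\in J}A_i=E_{k_{J+1}}A-E_{k_J}A .
\]
Then $\Phi(A)=\sum_J\Phi(G_J)$ and $\|G_J\|\le2$.

\smallskip\noindent\emph{Step 1: Localizing the oscillation.}
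Let $\chi_i\in\cD_{iL}$ be the spectral projection of $E_{iL}(A_i^*A_i)$ for
$(B^{-3},\infty)$. On $\cD_{(i+1)L}$ the map $E_{iL}$ is an average of $B$
unitary conjugations, one of which is the identity. Hence
$A_i^*A_i\le B\,E_{iL}(A_i^*A_i)$, and
\begin{equation}\label{e.chi}
 \|A_i(1-\chi_i)\|\le1/B .
\end{equation}
Moreover,
$\chi_i\le B^3E_{iL}(A_i^*A_i)=B^3E_{iL}(|E_{(i+1)L}A|^2-|E_{iL}A|^2)$. By
telescoping we get the usual Carleson condition for a bounded martingale:
\begin{equation}\label{e.carl}
 E_k\sum_{i:\,iL\ge k}\chi_i\le B^3\qquad(0\le k\le N).
\end{equation}
Let $\beta_J:=R^{-1}\sum_{i\in J}\chi_i$, so that $0\le\beta_J\le1$. Let $h_J$
be the strictly lower triangular part of $\beta_J-E_{k_J}\beta_J$. Then
$h_J\in\cD_{k_{J+1}}$ and $E_{k_J}h_J=0$. Since $\Delta_k\chi_i=0$ for
$iL\le k$ and $\Delta_k=\Delta_kE_{k+1}$, condition \eqref{e.carl} gives
$\|\Delta_kh_J\|\le\|\Delta_k\beta_J\|\le B^3/R$. It also gives
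$E_{k_J}\beta_J\le B^3/R$. Therefore
\begin{equation}\label{e.h}
 \|h_J\|_\cB\le LB^3\le B^4,\qquad \beta_J\le h_J+h_J^*+B^{-5}.
\end{equation}
We put $\beta_J=h_J=0$ for $J\notin[0,D)$.

\smallskip\noindent\emph{Step 2: Comparing past and future.}
For an integer $j$, yet to be chosen, let
\[ h_J^\pm:=2^{-j}\sum_{\nu=1}^{2^j}h_{J\pm\nu}. \]
Then $h_J^-\in\cD_{k_J}$, $E_{k_{J+1}}h_J^+=0$ and $\|h_J^+\|_\cB\le B^4$. By
Lemma \ref{l.basic}\,e), $\|\pi(h_J)x\|\le MB^4$. The sequence
$v_J:=\pi(h_J^--h_J^+)x$ arises from $(\pi(h_J)x)_{J\in\Z}$ by a Fourier
multiplier of modulus
\[
 2^{1-j}\Bigl|\sum_{\nu=1}^{2^j}\sin\nu t\Bigr|
 \le C\min\bigl(2^j|t|,(2^j|t|)^{-1}\bigr)\qquad(|t|\le\pi).
\]
The squares of these functions have a bounded sum over $j$. By Plancherel's
theorem we can therefore fix $j\in(r,2r]$ with
\begin{equation}\label{e.v}
 \frac1D\sum_{0\le J<D}\|v_J\|\le CMB^4r^{-1/2}=CMB^{-4}.
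\end{equation}

\smallskip\noindent\emph{Step 3: A damping factor.}
Group the windows into \emph{stretches} of $2^j$ consecutive ones. There are
at least $2^r\ge B$ stretches. Let $\lambda:=B2^{-j}\le1$. Put $\psi_J:=1$ for
the first window of a stretch, and
\[ \psi_{J+1}:=(1-\lambda\beta_J)\psi_J \]
within the stretch. Then $\psi_J$ is a contraction in $\cD_{k_J}$. From
$(1-\lambda\beta_J)^2\le1-\lambda\beta_J$ we obtain by telescoping that
$\lambda\sum\psi_J^*\beta_J\psi_J\le1$, the sum being taken over one stretch.
Hence $\omega_i:=\chi_i\psi_J\in\cD_{iL}$, for $i\in J$, satisfies
\begin{equation}\label{e.omega}
 \text{the mean of $\omega_i^*\omega_i$ over each stretch is $\le1/B$.}
\end{equation}
For an operator $0\le\beta\le1$ the row $((1-\beta)^{1/2},\beta^{1/2})$ is a
contraction, so
$\|(1-\beta)\xi+\beta\zeta\|^2\le\|\xi\|^2+\langle\beta\zeta,\zeta\rangle$. We
apply this to $1-\psi_{J+1}=(1-\lambda\beta_J)(1-\psi_J)+\lambda\beta_J$. By
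induction and \eqref{e.h},
\[
 |1-\psi_J|^2\le\lambda\sum_{\nu=1}^{2^j}\beta_{J-\nu}
 \le B\bigl(h_J^-+(h_J^-)^*\bigr)+B^{-4}.
\]
Let $p$ be the spectral projection of $|h_J^-|$ for $[0,B^{-3}]$. Then
$\|(1-\psi_J)p\|\le2/B$, and $1-p=\Xi h_J^-$ for some $\Xi\in\cD_{k_J}$ of
norm at most $B^3$. Thus there are $e_J,\Xi_J\in\cD_{k_J}$ with
\begin{equation}\label{e.ideal}
 1-\psi_J=e_J+\Xi_Jh_J^-,\qquad\|e_J\|\le2/B,\quad\|\Xi_J\|\le2B^3 .
\end{equation}

\smallskip\noindent\emph{Step 4: Cancellation.}
Let $\psi_J'\in\cD_{k_J}$ be any contractions, and put $G:=\psi_J'^*G_J$. The
matrices $Ge_J$ and $G\Xi_J$ lie in $\cD_{k_{J+1}}$ and are strictly lower
triangular with respect to the blocks of size $2^{k_J}$. By \eqref{e.ideal}
and Lemma \ref{l.basic}\,e),
\[
 \Phi(G(1-\psi_J))=\Phi(Ge_J)+\Phi(G\Xi_Jh_J^+)+\Phi(G\Xi_J;v_J,y).
\]
By Lemma \ref{l.basic}\,b) and \eqref{e.besov}, the three terms are bounded in
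modulus by $4RL/B$, by $4B^7=4R/B$, and by $4B^3RLM\|v_J\|$. Together with
\eqref{e.v} this gives
\begin{equation}\label{e.cancel}
 \sum_J|\Phi(\psi_J'^*G_J(1-\psi_J))|\le CM^2N/B .
\end{equation}

\smallskip\noindent\emph{Step 5: Loss of energy.}
We claim that
\begin{equation}\label{e.loss}
 \frac1{RD}\sum_i[\omega_ix^{iL}]^2\le\theta+2M^2/B .
\end{equation}
Fix a stretch. It consists of the $i$ with $k_-\le iL<k_+$, where
$k_+-k_-=2^jRL$. For each dyadic interval $P$ of length $2^{k_+}$ choose
$n_P\ge0$, and let $u$ be the vector whose restriction to $P$ is
$T^{n_P}x_P^{k_+}$. Then $\|u\|\le[x^{k_+}]\le1$, and $\|u\|$ can be made
arbitrarily close to $[x^{k_+}]$.

Let $i$ belong to the stretch, and let $Q$ be dyadic of length $2^{iL}$. Write
$\xi:=x_Q^{iL}$, and let $\omega$ be the block of $\omega_i$ on $Q$. The
restriction of $u$ to $Q$ is $u_Q=T^m\xi$ for some $m\ge0$. With
$\delta:=(1-\omega^*\omega)^{1/2}$ we have, for $n\le m$,
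\[
 \|T^n\omega\xi\|^2=\|T^n\xi\|^2-\|T^n\delta\xi\|^2
 \le\|T^n\xi\|^2-M^{-2}\bigl(\|u_Q\|^2-\|\omega u_Q\|^2\bigr).
\]
For $n>m$ we have $\|T^n\omega\xi\|\le M\|\omega u_Q\|$. Since
$\|u_Q\|\le\sup_n\|T^n\xi\|$, the two cases combine to
\[
 \sup_n\|T^n\omega\xi\|^2
 \le\sup_n\|T^n\xi\|^2-M^{-2}\|u_Q\|^2+M^2\|\omega u_Q\|^2 .
\]
Sum over $Q$, average over $i$, and use \eqref{e.omega}. The mean of
$[\omega_ix^{iL}]^2$ over the stretch is then seen to be at most
\[
 [x^{k_-}]^2-M^{-2}[x^{k_+}]^2+M^2/B
 \le\theta+\bigl([x^{k_-}]^2-[x^{k_+}]^2\bigr)+M^2/B .
\]
The middle terms telescope over the stretches, and \eqref{e.loss} follows.

\smallskip\noindent\emph{Step 6: Conclusion.}
The situation is symmetric under reversing the order of the indices $s,t$ and
passing from $(A,T,x,y)$ to $(A^*,T^*,y,x)$. So we also obtain projections
$\chi_i'\in\cD_{iL}$ and contractions $\psi_J'\in\cD_{k_J}$ with
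\[
 \|(1-\chi_i')A_i\|\le1/B,\qquad
 \sum_J|\Phi((1-\psi_J')^*G_J)|\le CM^2N/B ,
\]
such that \eqref{e.loss} holds for $[\omega_i'y^{iL}]_*$, where
$\omega_i':=\chi_i'\psi_J'$. Now
\begin{align*}
 G_J={}&(1-\psi_J')^*G_J+\psi_J'^*G_J(1-\psi_J)\\
 &+\sum_{i\in J}\psi_J'^*(A_i-\chi_i'A_i\chi_i)\psi_J
 +\sum_{i\in J}\omega_i'^*A_i\omega_i .
\end{align*}
By \eqref{e.chi} and \eqref{e.besov}, each term of the first sum has
$\cB$-norm at most $2L/B$. To the second sum we apply Lemma
\ref{l.basic}\,c), the Cauchy--Schwarz inequality and \eqref{e.loss}. With
\eqref{e.cancel} we arrive at
\[ |\Phi(A)|\le CM^2N/B+\kappa(L)\,N\,(\theta+2M^2/B). \]
As $\kappa(L)\le1$, this is the assertion.
\end{proof}

\begin{cor}\label{c.kappa}
$\kappa(N)\lesssim\theta^{\frac12\log^*N}$ for all $N\ge1$.
\end{cor}

\begin{proof}
Let $L_0:=\lceil2\log_2M\rceil$ and $L_{d+1}:=L_d'$. Then $L_d\ge L_0+d^2$,
so Proposition \ref{p.gain} gives
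\[
 \kappa(L_d)\le\theta^d\Bigl(1+C\sum_{i\ge0}\theta^{-i-1}2^{-i^2}\Bigr)
 \lesssim\theta^d .
\]
Since $13L'\le\exp\exp(13L)$, we have $\log^*N\le\log^*(13L_0)+2d+2$ for
$N<L_{d+1}$. Also $\theta^{\log^*(13L_0)}\gtrsim1$, because
$-\log\theta\lesssim M^{-2}$. Now use $\kappa(N)\le2\kappa(L_d)$ if
$L_d\le N<L_{d+1}$, and $\kappa(N)\le1$ if $N<L_0$.
\end{proof}

\subsection{The discrete case}

\begin{thm}\label{t.disc}
The estimate
\[ \|f(T)\|\le C\,M^2\,\Omega_M(b/a)\,\|f\|_\infty \]
holds under the following assumptions:
\begin{enumerate}[1)]
\item $a\le b$ are positive integers;
\item $T$ is a Hilbert space operator with $\|T^n\|\le M$ for $0\le n\le b$;
\item $f=\sum_{n=a}^bc_nz^n$ has scalar or matrix coefficients.
\end{enumerate}
\end{thm}

\begin{proof}
Suppose first that all powers of $T$ are bounded by $M$. Choose $k,N$ with
$2^k\le a<2^{k+1}$ and $2b\le2^N<4b$. The Toeplitz matrix $A=(c_{t-s})$ of
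size $2^N$ satisfies $\|A\|\le\|f\|_\infty$ and $E_kA=0$. For unit vectors
$\xi,\zeta$ let $x_s:=T\xi$ for all $s$. Let $y_t:=\zeta$ for $t\ge2^{N-1}$,
and $y_t:=0$ otherwise. Then
$\Phi(A;x,y)=2^{N-1}\langle f(T)\xi,\zeta\rangle$, and Lemma \ref{l.basic}
yields
\[
 \|f(T)\|\le\sqrt2\,M^2L\,\kappa(L)\,\|f\|_\infty,\qquad
 L:=N-k\asymp1+\log(b/a).
\]
Corollary \ref{c.kappa} finishes this case.

In general, use a de la Vall\'ee Poussin kernel to write $f=f_1+f_2$, with
frequencies in $[a,b/2]$ and $[b/4,b]$ respectively, and with
$\|f_i\|_\infty\le4\|f\|_\infty$. Let $S$ be the nilpotent forward shift on
$\C^{\{0,\dots,b\}}$. The first case applies to $T\otimes S$. Testing on the
indicator vectors of $[0,b]$ and $[b/2,b]$ shows that
$\|f_1(T)\|\le\sqrt2\,\|f_1(T\otimes S)\|$. Finally, with
$m:=\lceil b/4\rceil$,
\[
 m\langle f_2(T)\xi,\zeta\rangle
 =\sum_{0\le t<m}\ \sum_{0\le s\le b}
 \langle\widehat{f_2}(s+t)T^s\xi,T^{*t}\zeta\rangle .
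\]
The Hankel matrix here has norm at most $\|f_2\|_\infty$, so
$\|f_2(T)\|\le CM^2\|f\|_\infty$.
\end{proof}

\subsection{The continuous case}

\begin{thm}\label{t.cont}
The estimate
\[ \|\rmT_\mu\|\le C\,M^2\,\Omega_M(b/a)\,\|\widehat\mu\|_\infty \]
holds under the following assumptions:
\begin{enumerate}[1)]
\item $0<a<b<\infty$;
\item $(T(s))_{s\ge0}$ is a $C_0$-semigroup on a Hilbert space with
$\|T(s)\|\le M$ for $0\le s\le b$;
\item $\mu$ is a complex measure supported in $[a,b]$.
\end{enumerate}
\end{thm}

\begin{proof}
Convolve $\mu$ with smooth probability densities on $[-\delta,0]$. This does
not increase $\|\widehat\mu\|_\infty$, and the resulting operators tend
strongly to $\rmT_\mu$ as $\delta\to0$. So we may assume that $\mu$ has a
smooth density $g$ supported in $[a/2,b]$. Let
$f_h(z):=h\sum_ng(nh)z^n$. As $h\to0$, the Riemann sums $f_h(T(h))$ tend
strongly to $\rmT_\mu$. By Poisson summation,
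$f_h(\ue^{-\ui ht})=\sum_{\nu\in\Z}\widehat g(t+2\pi\nu/h)$, whence
$\limsup\|f_h\|_\infty\le\|\widehat g\|_\infty$. Now apply Theorem
\ref{t.disc}.
\end{proof}

\section{Systems and Their Kernels}\label{s.sys}

This section provides the building blocks for the examples. Let $I$ be a
finite totally ordered set. A \emph{system} on $I$ consists of
finite-dimensional Hilbert spaces $H_t$, possibly zero, and operators
$S(t,s):H_s\oplus\C\to H_t\oplus\C$ for $s<t$, such that
\begin{equation}\label{e.law}
 S(t,s)=S(t,r)\begin{pmatrix}1&0\\0&0\end{pmatrix}S(r,s)\qquad(s<r<t).
\end{equation}
We say that $S(t,s)$ maps a \emph{state} and an \emph{input} to a new state
and an \emph{output}. The \emph{kernel} of the system is the strictly lower
triangular matrix $\phi$ whose entry $\phi(t,s)$ is the scalar corner of
$S(t,s)$. In this section $M\ge1$ is arbitrary, and $\cR(M)$ denotes the class
of kernels of systems with $\|S(t,s)\|\le M$ for all $s<t$.

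Products of ordered sets are ordered lexicographically, with the \emph{last}
coordinate the most significant. Tensor products of matrices are indexed
accordingly. If $\phi\in\cR(M)$, then $\phi\otimes1\in\cR(M)$: take
consecutive copies of the system, with zero transitions between different
copies. The standard basis vectors of $\C^I$ are denoted by $e_a$.

\begin{lemma}\label{l.real}
Let $\phi\in\cR(M)$ be a kernel on $\{0,\dots,p-1\}$. Then there are an
operator $T$ on a finite-dimensional Hilbert space and unit vectors $x,y$ with
$T^p=0$ and
\[
 \|T^n\|\le M,\qquad
 \langle T^nx,y\rangle=\frac1p\sum_{t-s=n}\phi(t,s)\qquad(n\ge0).
\]
\end{lemma}

\begin{proof}
On $\bigoplus_t(\C\oplus H_t\oplus\C)$ let $T$ annihilate the last summand and
map the $s$-th summand to the next one by
$(\alpha,v,\beta)\mapsto(0,S(s+1,s)(v,\alpha))$. By \eqref{e.law}, $T^n$ is
given in the same way by the operators $S(s+n,s)$. Let all components of $x$
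be $p^{-1/2}(1,0,0)$, and all components of $y$ be $p^{-1/2}(0,0,1)$.
\end{proof}

\subsection{Amplification}

The first construction will account for the factor $M^2$.

\begin{lemma}\label{l.amp}
Let $\phi\in\cR(M)$, $0<\eps\le1$ and $\lambda\ge1/\eps$. Let $V$ be an
$\ell\times\ell$ contraction whose entries have modulus at most
$\eps/\lambda$. Then $\lambda^2\,V\otimes\phi\in\cR((1+\eps)\lambda M)$.
\end{lemma}

\begin{proof}
As state space at $(b,t)$ take
$\C^{\{a<b\}}\oplus(\C^\ell\otimes H_t)\oplus\C^{\{a>b\}}$. We define the
transition from $(b,s)$ to $(c,t)$ on a state $(h,v,g)$ and an input $\alpha$.
Let $w:=h+\lambda\alpha e_b$. If $s=t$, the new state is $(w,v,g_{>c})$ and
the output is $\lambda g_c$. If $s<t$, put
$(v',\gamma):=(1\otimes S(t,s))(v,w)$. Then the new state is
$(0,v',(V\gamma)_{>c})$ and the output is $\lambda(V\gamma)_c$.

The law \eqref{e.law} is inherited from $S$, and the kernel is
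$\lambda^2V\otimes\phi$. Write a transition as a $2\times2$ operator matrix.
Its off-diagonal entries have norm at most $\lambda M$. Its diagonal entries
have norms at most $M$ and $\lambda^2(\eps/\lambda)M$, and both of these are
at most $\eps\lambda M$.
\end{proof}

\subsection{Repetition over many scales}

The second construction is the main one. Fix a positive matrix $\rho$ on
$\C^I$ with unit diagonal and $\|\rho-1\|\le\eta$, where $0<\eta\le1/2$. Fix
$N\ge1$ and put
\[ \Lambda:=2(\lceil\log_2N\rceil+1),\qquad\delta:=6\sqrt\eta\,\Lambda^2 . \]

\begin{prop}\label{p.rep}
If $\phi\in\cR(M)$ is a kernel on $I$, then
\[
 \theta(M)\sum_{k=0}^{N-1}\rho^{\otimes k}\otimes\phi\otimes
 1^{\otimes(N-1-k)}\ \in\ \cR\bigl((1+\delta)^2M\bigr).
\]
\end{prop}

It is essential that $\delta$ depends only logarithmically on $N$. For the
proof we need some notation. Let $\xi_a:=\rho^{1/2}e_a$, a unit vector, and
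$\cK_l:=(\C^I)^{\otimes l}$. For $t=(t_0,\dots,t_{N-1})\in I^N$ let
$\xi_t^{l,k}:=\xi_{t_l}\otimes\dots\otimes\xi_{t_{k-1}}$ and
\[ F_t:=\bigoplus_{l=0}^{N-1}\cK_l\otimes\C^{\{a<t_l\}} . \]
For $\alpha\in\C$ and $h=(h_l)\in F_t$ define
\[
 \Sigma_{t,k}(\alpha,h):=\alpha\,\xi_t^{0,k}
 +\sum_{l<k}(1\otimes\rho^{1/2})h_l\otimes\xi_t^{l+1,k}\ \in\cK_k .
\]
The \emph{level} of a pair $s<t$ is the largest $k$ with $s_k\ne t_k$. For
this $k$, the part $h_{>k}$ of any $h\in F_s$ also belongs to $F_t$.

\begin{lemma}\label{l.norm}
There are Hilbert norms $|\cdot|_t$ on the spaces $F_t$ with the following two
properties. If $s<t$ has level $k$ and $h\in F_s$, then
\begin{equation}\label{e.n1}
 \|\Sigma_{s,k}(\alpha,h)\|^2+\|h_k\|^2+|h_{>k}|_t^2
 \le(1+\delta)^2\bigl(|\alpha|^2+|h|_s^2\bigr).
\end{equation}
If $h\in F_t$ and $h_l=0$ for $l<k$, then
\begin{equation}\label{e.n2}
 |h|_t^2\le(1+\delta)^2\bigl(\|h_k\|^2+|h_{>k}|_t^2\bigr).
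\end{equation}
\end{lemma}

\begin{proof}
We use the dyadic device of Rademacher and Menshov. Let
$p:=\lceil\log_2N\rceil$, and let $X$ be $\C^{\{0,\dots,N-1\}}$ with the
Hilbert norm $\|c\|_X^2:=\sum_Q|\sum_{l\in Q}c_l|^2$. Here $Q$ runs over the
dyadic subintervals of $[0,2^p)$, and $c$ is extended by zero. A point lies in
$p+1$ of them, any interval is a disjoint union of at most $2(p+1)$ of them,
and a cut divides at most $p$ of them. Consequently the basis vectors
$\mathbf e_l$ of $X$, the functionals $c\mapsto\sum_{l<k}c_l$, and the
coordinate projections $R_{\le k}$ and $R_{>k}$ all have norm at most
$\Lambda$. We write $X_{\le k}:=R_{\le k}X$.

For $b\in I$ let $V_b:=\spn\{\xi_a:a\le b\}\ominus\C\xi_b$. If
$c\in\C^{\{a<b\}}$, then $\rho^{1/2}c\in V_b\oplus\C\xi_b$ and
\begin{equation}\label{e.angle}
 |\langle\rho^{1/2}c,\xi_b\rangle|=|\langle(\rho-1)c,e_b\rangle|
 \le\eta\|c\|\le2\eta\|\rho^{1/2}c\| .
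\end{equation}
Thus for $h\in F_t$ we can write
$(1\otimes\rho^{1/2})h_l=h_l^\perp+u_l\otimes\xi_{t_l}$, where
\[
 h_l^\perp\in\cK_l\otimes V_{t_l},\qquad
 \|h_l^\perp\|\le(1+\eta)\|h_l\|,\qquad\|u_l\|\le\eta\|h_l\| .
\]
The subspaces $W_{t,l}:=\cK_l\otimes V_{t_l}\otimes\xi_t^{l+1,N}$ of $\cK_N$
are mutually orthogonal. In $\cK_N\otimes X$ consider
\[
 r_t(h):=\sum_lu_l\otimes\xi_t^{l,N}\otimes\mathbf e_l,\qquad
 Z_t:=\bigoplus_lW_{t,l}\otimes X_{\le l}.
\]
We put $d_t(h):=\dist(r_t(h),Z_t)$ and define
\[ |h|_t^2:=\sum_l\|h_l\|^2+\eta^{-1}d_t(h)^2 . \]
Since $d_t(h_k)\le\eta\Lambda\|h_k\|$, the triangle inequality gives
\eqref{e.n2}, even with $\sqrt\eta\Lambda$ in place of $\delta$.

Consider the operator that acts as $1\otimes R_{>l}$ on $W_{t,l}\otimes X$ for
each $l$, and as the identity on the orthogonal complement of these spaces. It
has norm at most $\Lambda$ and annihilates $Z_t$. It fixes $r_t(h)$, because
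$u_j\otimes\xi_t^{j,N}\perp W_{t,l}$ for $j\le l$. Hence
\begin{equation}\label{e.rd}
 \|r_t(h)\|\le\Lambda\,d_t(h).
\end{equation}

Now let $s<t$ have level $k$, let $h\in F_s$ and $r:=r_s(h)$. Let
$\zeta=\sum_l\zeta_l$ be the orthogonal projection of $r$ onto $Z_s$. Then
\[
 r_t(h_{>k})=R_{>k}r=(r-\zeta)+\zeta_{>k}+\zeta',\qquad
 \zeta':=\zeta_{\le k}-R_{\le k}r .
\]
Here $\zeta_{>k}\in Z_t$, and $\|\zeta'\|\le2\Lambda\|r\|$. Moreover,
\[
 \zeta'\in\cK_k\otimes\spn\{\xi_a:a\le s_k\}\otimes\xi_t^{k+1,N}
 \otimes X_{\le k}.
\]
As $s_k<t_k$, estimate \eqref{e.angle} shows that
$\dist(\zeta',Z_t)\le2\eta\|\zeta'\|$. With \eqref{e.rd} we obtain
\begin{equation}\label{e.dd}
 d_t(h_{>k})\le(1+4\eta\Lambda^2)\,d_s(h).
\end{equation}
Finally,
\[
 \Sigma_{s,k}(\alpha,h)
 =\Bigl(\alpha\xi_s^{0,k}+\sum_{l<k}h_l^\perp\otimes\xi_s^{l+1,k}\Bigr)
 +\sum_{l<k}u_l\otimes\xi_s^{l,k}.
\]
The terms in the bracket are orthogonal, and the last sum has norm at most
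$\Lambda\|r\|$. So
\[
 \|\Sigma_{s,k}(\alpha,h)\|
 \le(1+\eta)\Bigl(|\alpha|^2+\sum_{l<k}\|h_l\|^2\Bigr)^{1/2}
 +\sqrt\eta\,\Lambda^2\,|h|_s .
\]
Together with \eqref{e.dd} this proves \eqref{e.n1}, since
$\eta+\sqrt\eta\Lambda^2+4\eta\Lambda^2\le\delta$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p.rep}]
Let $S$ be a system with kernel $\phi$ and bound $M$, and put
$q:=\theta(M)^{1/2}$. As in Foguel's example, we attach a forward and a
backward part to it. On
$\widetilde H_b:=\C^{\{a<b\}}\oplus H_b\oplus\C^{\{a>b\}}$ define, for $b<c$,
\[
 \widetilde S(c,b)(h,v,g;\alpha):=(h+\alpha e_b,\,v',\,g_{>c};\ g_c+q\gamma),
 \qquad(v',\gamma):=S(c,b)(v,q\alpha).
\]
This is a system with kernel $\theta(M)\phi$. Since $M^{-2}+q^2=1$, we have
$|g_c+q\gamma|^2\le M^2|g_c|^2+|\gamma|^2$. So the squared norm of the image
is at most
\[
 \|h\|^2+|\alpha|^2+M^2\|g\|^2+M^2\bigl(\|v\|^2+q^2|\alpha|^2\bigr).
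\]
As $1+M^2q^2=M^2$, it follows that $\|\widetilde S(c,b)\|\le M$.

Let $F_t'$, $\Sigma'_{t,k}$ and $|\cdot|_t'$ be the objects defined above for
the reversed order on $I$. As state space at $t\in I^N$ take
\[
 \bigoplus_{l<N}\cK_l\otimes\widetilde H_{t_l}
 =F_t\oplus\Bigl(\bigoplus_{l<N}\cK_l\otimes H_{t_l}\Bigr)\oplus F_t' .
\]
The three summands on the right are orthogonal. They carry the norm
$|\cdot|_t$, the usual norm, and the norm \emph{dual} to $|\cdot|_t'$ with
respect to the usual inner product. If $s<t$ has level $k$, the transition
acts on a state $(h,v,g)$ and an input $\alpha$ as follows.
\begin{enumerate}[1)]
\item Form $w:=\Sigma_{s,k}(\alpha,h)$ and discard the components with $l<k$.
\item Apply $1\otimes\widetilde S(t_k,s_k)$ to the $k$-th component and $w$.
This gives the new $k$-th component and a vector $w'\in\cK_k$. Keep the
components with $l>k$.
\item For $l<k$ put $h_l=0$ and $v_l=0$. Define the output and the new
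$(g_l)_{l<k}$ as the components of $(\Sigma'_{t,k})^*w'$, the adjoint being
taken for the usual inner products.
\end{enumerate}
In the intermediate spaces we measure $h_{>k}$ by $|\cdot|_t$. We measure
$g_{>k}$ by the dual of the restriction of $|\cdot|_s'$ to the components
$l>k$, and everything else by the usual norms. Then operation 1) has norm at
most $1+\delta$, by \eqref{e.n1} and the adjoint of \eqref{e.n2} for the
reversed order. Operation 2) has norm at most $M$. Operation 3) has norm at
most $1+\delta$, by \eqref{e.n2} and the adjoint of \eqref{e.n1} for the
reversed order. The zero state and the input $1$ produce the output
\[
 \theta(M)\phi(t_k,s_k)\langle\xi_s^{0,k},\xi_t^{0,k}\rangle
 =\theta(M)\phi(t_k,s_k)\prod_{l<k}\rho(t_l,s_l),
\]
which is the required kernel.

It remains to check \eqref{e.law}. Let $s<r$ and $r<t$ have levels $k_1$ and
$k_2$. After the first transition the $F_r$-component $\hat h$ is given by
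$\hat h_{<k_1}=0$, $\hat h_{>k_1}=h_{>k_1}$ and
$\hat h_{k_1}=h_{k_1}+\Sigma_{s,k_1}(\alpha,h)\otimes e_{s_{k_1}}$. By the
definition of $\Sigma$,
\begin{equation}\label{e.sigma}
 \Sigma_{r,k}(0,\hat h)=\Sigma_{s,k}(\alpha,h)\qquad(k>k_1).
\end{equation}
If $k_1<k_2$, the first transition leaves the components $l\ge k_2$ unchanged,
and \eqref{e.law} follows from \eqref{e.sigma}. If $k_1=k_2$, then $w=0$ in
the second transition, and \eqref{e.law} follows from the law for
$\widetilde S$. If $k_1>k_2$, the second transition meets $h_l=0$ and $v_l=0$
for $l\le k_2$, so it acts only on the $F'$-component. Its action there,
including the output, is the adjoint of the map $(\alpha,g)\mapsto\hat g$ from
$t$ to $r$ for the reversed order. So \eqref{e.law} is the adjoint of
$\Sigma'_{r,k_1}(0,\hat g)=\Sigma'_{t,k_1}(\alpha,g)$, which is
\eqref{e.sigma} for the reversed order.
\end{proof}

\section{Optimality}\label{s.lower}

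\subsection{The discrete case}

We return to the standing assumption $M\ge M_*$.

\begin{prop}\label{p.ex}
For each integer $m\ge0$ there are an operator $T$ on a finite-dimensional
Hilbert space and a scalar polynomial $f\ne0$ such that
\begin{enumerate}[1)]
\item $\|T^n\|\le M$ for all $n$;
\item $T^p=0$ and $\deg f\le p$ for some $p\le CM^2\ue^{Cm}$;
\item the frequencies of $f$ lie in an interval $[a,b]$ with $a>0$ and
$b/a\le2\ue^{Cm}$;
\item $\|f(T)\|\ge c\,M^2\,\Omega_M(\ue^m)\,\|f\|_\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1: Parameters.}
Let $\eps_i:=2^{-i}\eps_0$, with $\eps_0\le1/10$ so small that
$\Pi:=\prod_{i\ge1}(1+\eps_i)^2\le\sqrt{M_*}$. We write
\[
 M/\Pi=\lambda_0\lambda_1\cdots\lambda_{i_0},\qquad
 \sqrt{M_*}\le\lambda_0\le C,\qquad
 \eps_i^{-1}\le\lambda_i\le\eps_i^{-3}\quad(1\le i\le i_0).
\]
To achieve this, take $i_0\ge0$ maximal with
$\sqrt{M_*}\prod_{1\le i\le i_0}\eps_i^{-1}\le M/\Pi$ and put the remaining
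factor into $\lambda_{i_0}$. Let $\lambda_i:=1$ for $i>i_0$, and
\[ M_i:=\lambda_0\prod_{1\le j\le i}(1+\eps_j)^2\lambda_j\ \nearrow\ M . \]
For $1\le i\le i_0$ we have $M_i\ge1/\eps_i$, and for $i\ge i_0$ we have
$M\le(1+C\eps_i)M_i$. In both cases $\theta(M_i)\ge\theta-C\eps_i$. Since also
$\theta(M_i)\ge1-1/M_*$ for all $i\ge0$, we get
\begin{equation}\label{e.theta}
 \prod_{0\le i<d}\theta(M_i)\gtrsim\theta^d\qquad(d\ge0).
\end{equation}

Let $N_1$ be a sufficiently large integer, depending only on $M_*$, and put
\[
 N_{i+1}:=\bigl\lceil\exp\exp\sqrt{N_i}\,\bigr\rceil,\qquad
 \eta_i:=(\log N_i)^{-6}.
\]
We may assume that $\eps_i\log N_i$ exceeds any prescribed constant for all
$i\ge1$. We may also assume that $N_{i+1}^{1/4}\ge\exp\exp(N_i^{1/4})$, so
that $\log^*N_i\ge2(i-1)$.

If $m=0$, let $d:=0$. Otherwise choose $d\ge1$ with
$N_1\cdots N_{d-1}\le m<N_1\cdots N_d$. Put $n_i:=N_i$ for $i<d$ and
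$n_d:=\lfloor m/(N_1\cdots N_{d-1})\rfloor\le N_d$. In either case
\begin{equation}\label{e.d}
 n_1\cdots n_d\asymp1+m,\qquad 2d\le\log^*(\ue^m)+4 .
\end{equation}

\smallskip\noindent\emph{Step 2: The kernel.}
For a trigonometric polynomial $u$ let
$[u]_\ell:=(\widehat u(t-s))_{0\le s,t<\ell}$. For $1\le i\le i_0$ take
$U_i,\ell_i$ from Lemma \ref{l.chirp} with the parameters $\eps_i,\lambda_i$.
For $i>i_0$ let $U_i:=1$ and $\ell_i:=1$. Define $\phi_0:=[z]_3$ and, for
$1\le i\le d$,
\[
 \phi_i:=\lambda_i^2\,\theta(M_{i-1})\,[U_i]_{\ell_i}\otimes
 \sum_{n=0}^{n_i-1}\rho_i^{\otimes n}\otimes(\phi_{i-1}\otimes[1]_3)
 \otimes1^{\otimes(n_i-1-n)} .
\]
Here $\rho_i:=1\otimes[1+\eta_i\re z]_3$ has the same size as
$\phi_{i-1}\otimes[1]_3$. Using zero state spaces we see that
$\phi_0\in\cR(1)$. Proposition \ref{p.rep} applies at stage $i$ with
$\delta\le C/\log N_i$, so that $(1+\delta)^2\le1+\eps_i$. Combining it with
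Lemma \ref{l.amp} when $i\le i_0$, we obtain inductively $\phi_i\in\cR(M_i)$.

If $M\ge3M_d$, we amplify once more, with $\eps=1/2$,
$\lambda:=2M/(3M_d)$ and $U,\ell$ from Lemma \ref{l.chirp}. Otherwise let
$\lambda=\ell=1$ and $U=1$. Then
\[
 \phi:=\lambda^2[U]_\ell\otimes\phi_d\in\cR(M),\qquad\ell\lesssim M^2 .
\]
The size $p_i$ of $\phi_i$ satisfies $p_i=\ell_i(3p_{i-1})^{n_i}$, and
$\log\ell_i\lesssim i$. So the quotient $(\log p_i)/(n_1\cdots n_i)$ increases
by at most $Ci2^{-i}$ at stage $i$, and $\log p_d\lesssim1+m$. Let $T,x,y$ be
given by Lemma \ref{l.real} for $\phi$, with $p=\ell p_d$.

Multiplying out, we have
\[
 \phi=g\sum_{k\in\cS}\ \bigotimes_{j=1}^q[u_{jk}]_{b_j},\qquad
 g:=\lambda^2\prod_{i=1}^d\lambda_i^2\theta(M_{i-1})\gtrsim M^2\theta^d,
\]
where we used \eqref{e.theta}. The positions $j$ are of three kinds.
\begin{itemize}
\item The \emph{signal} positions come from copies of $\phi_0$. They form the
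set $\cS$, which has $n_1\cdots n_d$ elements. Here $b_j=3$, $u_{kk}=z$, and
$u_{jk}=1$ for $j\ne k$.
\item At the \emph{drift} positions $b_j=3$, and $u_{jk}$ is $1$ or
$1+\eta_i\re z$. The latter occurs only for $j<k$.
\item At the \emph{mask} positions $u_{jk}=1$, except that each of
$U,U_1,\dots,U_d$ occurs once, at a position $j<k$.
\end{itemize}
We attach a variable $z_j\in\T$ to each position, and write $\E_k$ for
integration over the variables $z_j$ with $j>k$. For $k\in\cS$ let
\[
 \tau_k:=\prod_{j\text{ drift}}\Bigl(1+\frac{u_{jk}(z_j)-1}3\Bigr),\qquad
 \upsilon_k:=\prod_{j\text{ mask}}\overline{u_{jk}(\overline{z_j})} .
\]
Thus $\tau_k$ is a Riesz product and $|\upsilon_k|\le1$.

\smallskip\noindent\emph{Step 3: A Carleson family.}
We construct functions $0\le\chi_k\le1$, $k\in\cS$, such that $\chi_k$ depends
only on the drift variables before $k$, and
\begin{equation}\label{e.family}
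 \sum_k\int\chi_k\tau_k\ge\tfrac12\,n_1\cdots n_d,\qquad
 \E_k\sum_{l>k}\chi_l\le C\quad(k\in\cS).
\end{equation}
This is done for $\phi_0,\dots,\phi_d$ in turn, starting with $\chi=1$ for
$\phi_0$. The positions of $\phi_i$ begin with a mask position. Then, for
$n=0,\dots,n_i-1$, there follows a copy of the positions of $\phi_{i-1}$ and a
drift position, whose variable we call $\zeta_n$. A signal position is a pair
$(k,n)$, with $k$ a signal position in the $n$-th copy, and
\[
 \tau_{(k,n)}=\tau_k\prod_{j<n}r(\zeta_j),\qquad
 r(\zeta):=1+\tfrac13\eta_i\re\zeta .
\]
Let $\gamma:=\int r^{1/2}\le1-c\eta_i^2$ and
$\Theta:=1/(\eps_i(1-\gamma))$. Then $\Theta/(1-\gamma)\le(\log N_i)^{25}$.
Put
\[
 Y_n:=\Bigl\{\ \sum_{s=0}^n\ \prod_{s\le j<n}r(\zeta_j)^{-1/2}\le\Theta\Bigr\}.
\]
With respect to the density $\prod_{j<n}r(\zeta_j)$, the sum has mean at most
$1/(1-\gamma)$. So $Y_n$ has probability at least $1-\eps_i$ for this density.
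On the other hand, for each $s\le n$,
\begin{equation}\label{e.Y}
 \mathbf 1_{Y_n}\le\Theta\prod_{s\le j<n}r(\zeta_j)^{1/2},
\end{equation}
and the right-hand side has integral $\Theta\gamma^{n-s}$. Define
$\chi_{(k,n)}:=\mathbf 1_{Y_n}\chi_k$, except that $\chi_{(k,n)}:=0$ if $i<d$
and $n<\eps_iN_i$.

At stage $i$ the mean of the numbers $\int\chi_k\tau_k$ is multiplied by at
least $1-3\eps_i$. So it is at least $7/10$ in the end. Let $\mathsf a_i$ be
the value of $\sum_k\int\chi_k$ at stage $i$, and let $\mathsf c_i$ be the
best constant in the second inequality of \eqref{e.family} at that stage. Then
$\mathsf a_0=1$ and $\mathsf c_0=0$. By \eqref{e.Y} with $s=0$ and induction,
\[
 \mathsf a_i\le\mathsf a_{i-1}(\log N_i)^{25}\gamma^{\eps_iN_i}
 \le\exp(-N_i^{2/3})\qquad(1\le i<d).
\]
To estimate $\mathsf c_i$, fix a signal position in the $n$-th copy. The later
positions in the same copy contribute at most $\mathsf c_{i-1}$. By
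\eqref{e.Y} for $Y_{n'}$ with $s=n$, a copy $n'>n$ contributes at most
$\Theta\gamma^{n'-n}\mathsf a_{i-1}$. Hence
$\mathsf c_i\le\mathsf c_{i-1}+(\log N_i)^{25}\mathsf a_{i-1}$, and
\[
 \mathsf c_d\le(\log N_1)^{25}
 +\sum_{i\ge1}\exp\bigl(26\sqrt{N_i}-N_i^{2/3}\bigr)\le C .
\]
This proves \eqref{e.family}. Convolving all $\chi_k$ with one Fej\'er kernel
on $\T^q$ of high order preserves the stated properties. So we may assume that
the $\chi_k$ are trigonometric polynomials.

\smallskip\noindent\emph{Step 4: The polynomial.}
Take $w_k$ from Lemma \ref{l.jones} and put
\[ F:=\sum_{k\in\cS}z_k\,\upsilon_k\,\chi_k\,\ue^{-w_k}. \]
Then $\|F\|_\infty\le C$. Every frequency of $F$ has a positive last non-zero
entry, and this entry is not the first one. Let $F^\flat$ arise from $F$ by
convolution with $1+\re z$ in each drift variable. Then
$\|F^\flat\|_\infty\le C$, and the frequencies of $F^\flat$ lie in the box
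$|\nu_j|<b_j/2$.

Let $\beta_j:=b_1\cdots b_{j-1}$. Since $\sum_{j<k}(b_j-1)\beta_j<\beta_k$,
the map $\nu\mapsto\nu\cdot\beta$ is injective on this box, and
$\nu\cdot\beta$ has the sign of the last non-zero entry of $\nu$. Therefore
\[ f(z):=F^\flat(z^{\beta_1},\dots,z^{\beta_q}) \]
is a polynomial with $\|f\|_\infty\le C$. Its frequencies have the form
$\nu_1+\ell n$ with $|\nu_1|<\ell/4$ and $1\le n<p_d$, and $n=1$ if $m=0$.
This gives 2) and 3).

By Lemma \ref{l.real} and the injectivity just noted,
\[
 \langle f(T)x,y\rangle=g\sum_{k\in\cS}\ \sum_\nu\widehat{F^\flat}(\nu)
 \prod_j\Bigl(1-\frac{|\nu_j|}{b_j}\Bigr)\widehat{u_{jk}}(\nu_j).
\]
Fix $k$. Because of the signal variables, only the $k$-th term of $F$
contributes, and the inner sum splits into three factors. The signal variables
give $2/3$. By Lemma \ref{l.chirp}, the mask variables give a real number that
is at least $\frac12\prod_{i\ge1}(1-\eps_i)$. In a drift variable the
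frequencies $\pm1$ receive the weight $\frac12\cdot\frac23=\frac13$. So the
drift variables give $\int\chi_k\ue^{-w_k}\tau_k$, which equals
$\int\chi_k\tau_k$ because $\E_k\ue^{-w_k}=1$. By \eqref{e.family} and
\eqref{e.d},
\[
 \|f(T)\|\gtrsim g\,n_1\cdots n_d\gtrsim M^2\theta^d(1+m)
 \gtrsim M^2\Omega_M(\ue^m).\qedhere
\]
\end{proof}

\subsection{The continuous case}

\begin{thm}\label{t.opt}
Let $b\ge2a>0$. There are a $C_0$-semigroup on a Hilbert space with
$\sup_{s\ge0}\|T(s)\|\le M$ and a measure $\mu\ne0$ supported in $[a,b]$ such
that
\[ \|\rmT_\mu\|\ge c\,M^2\,\Omega_M(b/a)\,\|\widehat\mu\|_\infty . \]
\end{thm}

\begin{proof}
Apply Proposition \ref{p.ex} with the largest $m$ for which
$2\ue^{Cm}\le b/a$, and let $H$ be the space on which $T$ acts. Then
$1+m\asymp1+\log(b/a)$. On $\mathrm L^2([0,1);H)$ define
\[ (T(s)u)(t):=T^{\lfloor s+t\rfloor}u(s+t-\lfloor s+t\rfloor). \]
This is a $C_0$-semigroup with bound $M$, and $T(n)=1\otimes T^n$. The measure
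$\mu:=\sum_n\widehat f(n)\delta_n$ satisfies
$\|\widehat\mu\|_\infty=\|f\|_\infty$ and $\|\rmT_\mu\|=\|f(T)\|$. Rescaling
time moves its support into $[a,b]$.
\end{proof}

\section{Peller's Theorem and Similarity to Contractions}\label{s.pel}

Let $\Gamma(M,n)$ be the supremum of $\|f(T)\|$ over all Hilbert space
operators with $\sup_k\|T^k\|\le M$ and all scalar polynomials with
$\deg f\le n$ and $\|f\|_\infty\le1$.

\begin{thm}\label{t.pel}
For all $n\ge M^2$,
\[ \Gamma(M,n)\asymp M^2\,\Omega_M(n/M^2). \]
In particular, for $n\ge M^4$,
\[
 \Gamma(M,n)\asymp M^2\,(\log n)\,(1-M^{-2})^{\frac12\log^*n}.
\]
\end{thm}

\begin{proof}
Using a de la Vall\'ee Poussin kernel, write $f=f_1+f_2$ with
$\|f_i\|_\infty\le4$, where $\deg f_1\le2M^2$ and $f_2$ has its frequencies in
$[M^2,n]$. By the Cauchy--Schwarz inequality,
$\|f_1(T)\|\le M\sum_k|\widehat{f_1}(k)|\lesssim M^2$. Theorem \ref{t.disc}
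applies to $f_2$.

If $n\ge CM^2$, with $C$ from Proposition \ref{p.ex}, the lower estimate
follows from that proposition with the largest admissible $m$. If
$M^2\le n<CM^2$, use it with $m=0$ and with $M/\sqrt C$ in place of $M$,
provided that $M/\sqrt C\ge M_*$. In the remaining case $M\lesssim1$, and
$\Gamma(M,n)\ge1$ suffices.
\end{proof}

Matrix coefficients give access to similarity. We use Paulsen's theorem
\cite[Theorem 9.1]{Pau02}: if $\|f(T)\|\le C_0\|f\|_\infty$ for all matrix
polynomials $f$, then $\|RTR^{-1}\|\le1$ for some $R$ with
$\|R\|\|R^{-1}\|\le C_0$. The next result may be compared with Bourgain's
estimate \cite{Bou86} for polynomially bounded matrices, which is logarithmic
in the dimension.

\begin{cor}
Let $T$ be a Hilbert space operator with $T^n=0$ and $\sup_k\|T^k\|\le M$.
Then there is an invertible operator $R$ with
\[ \|RTR^{-1}\|\le1,\qquad\|R\|\,\|R^{-1}\|\le C\,M^2\,\Omega_M(n). \]
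For $n\ge M^4$ this is optimal up to the value of $C$.
\end{cor}

\begin{proof}
For a matrix polynomial $f$, a de la Vall\'ee Poussin mean $f_1$ of degree at
most $2n$ satisfies $f_1(T)=f(T)$ and $\|f_1\|_\infty\le3\|f\|_\infty$. Apply
Theorem \ref{t.disc} to $f_1-f_1(0)$, and then Paulsen's theorem. Conversely,
von Neumann's inequality gives
$\|f(T)\|\le\|R\|\|R^{-1}\|\|f\|_\infty$, and the operators used for the lower
estimate in Theorem \ref{t.pel} satisfy $T^n=0$.
\end{proof}

\begin{rems}\label{r.final}
\begin{enumerate}[1)]
\item The direct sum over $m$ of the operators in Proposition \ref{p.ex} is a
single operator with power bound $M$ that attains the order in Theorem
\ref{t.pel} for all large $n$ simultaneously.

\item If $M^2\ge\log^*(b/a)$, then $\Omega_M(b/a)\asymp1+\log(b/a)$. So
\eqref{e.haase} is optimal among the bounds of the form $M^2$ times a function
of $b/a$, although it is not optimal for any fixed $M$.

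\item The calculi in \cite{BGT21,ALM20} give estimates
$\|\rmT_\mu\|\le cM^2\|\mu\|_{\mathcal A}$ with a norm that does not depend on
$M$. By 2) and Theorem \ref{t.opt}, any such norm is at least a constant times
$\log(b/a)\,\|\widehat\mu\|_\infty$ for some $\mu\ne0$ on $[a,b]$, whenever
$b\ge2a$. Hence Theorem \ref{t.cont} cannot be obtained by estimating these
norms.
\end{enumerate}
\end{rems}

\appendix

\section{Two Lemmata}

Both statements are versions of classical constructions. The first uses a
quadratic phase.

\begin{lemma}\label{l.chirp}
Let $0<\eps\le1/2$ and $\lambda\ge1$. There are an integer
$1\le\ell\le C\lambda^2\eps^{-3}$ and a trigonometric polynomial $U$ with
frequencies in $(-\ell/4,\ell/4)$ such that
\[
 \|U\|_\infty\le1,\qquad\sup_\nu|\widehat U(\nu)|\le\frac\eps\lambda,\qquad
 \sum_\nu\Bigl(1-\frac{|\nu|}\ell\Bigr)|\widehat U(\nu)|^2\ge1-\eps .
\]
\end{lemma}

\begin{proof}
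Let $u(\ue^{\ui t}):=\ue^{\ui\omega t^2}$ for $|t|\le\pi$. Completing the
square and using the boundedness of the Fresnel integrals, we get
$|\widehat u(\nu)|\le C_0\omega^{-1/2}$ with an absolute constant $C_0\ge1$.
Take $\omega:=(C_0\lambda/\eps)^2$. The function $u$ is unimodular and
Lipschitz on $\T$, so $\sum|\widehat u(\nu)|^2=1$ and
$\sum|\nu||\widehat u(\nu)|^2\le\|u'\|_2\le2\pi\omega$. Let
$p:=\lceil6\pi\omega/\eps\rceil$ and $\ell:=4p$, and let $U$ be the Fej\'er
mean with $\widehat U(\nu)=(1-|\nu|/p)_+\,\widehat u(\nu)$. The sum in
question is at least $\sum(1-3|\nu|/p)|\widehat u(\nu)|^2\ge1-\eps$.
\end{proof}

The second is the device from Jones' solution of the $\overline\partial$-problem
\cite{Jon83}, transferred to $\T^q$.

\begin{lemma}\label{l.jones}
Let $\cS\subset\{1,\dots,q\}$, and let $\chi_k$, $k\in\cS$, be trigonometric
polynomials on $\T^q$ with $0\le\chi_k\le1$ and
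$\E_k\sum_{l>k}\chi_l\le C_0$. Then there are trigonometric polynomials $w_k$,
involving only variables that occur in the $\chi_l$, such that
\[ \sum_{k\in\cS}\chi_k\,|\ue^{-w_k}|\le\ue^{C_0+1}. \]
Each frequency of $w_k$, and hence of $\ue^{-w_k}-1$, has a positive last
non-zero entry, located at a position $>k$.
\end{lemma}

\begin{proof}
Let $u_k:=\sum_{l>k}\chi_l$ and $w_k:=2\sum\widehat{u_k}(\nu)z^\nu$, the sum
running over the $\nu$ described in the statement. These $\nu$ form an
additive semigroup, which gives the assertion on $\ue^{-w_k}-1$. As $u_k$ is
real, $\re w_k=u_k-\E_ku_k\ge u_k-C_0$. Therefore
\[
 \chi_k|\ue^{-w_k}|\le\ue^{C_0+1}\int_{u_k}^{u_k+\chi_k}\ue^{-t}\,\ud t .
\]
The intervals of integration lie in $[0,\infty)$ and do not overlap, so we can
sum over $k$.
\end{proof}

\end{document}
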